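\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{LEM}[THM]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aut}{\mathrm{Aut}(\C^2)}
\newcommand{\CC}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\numberwithin{equation}{section}

\title[Complete vector fields on $\C^2$]{Complete holomorphic vector fields on $\C^2$: ergodic flows and Suzuki's classification problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct free holomorphic actions of $\C$ on $\C^2$ which are ergodic for Lebesgue measure and preserve no analytic curve. Hence Suzuki's normal forms do not account for all complete vector fields on the plane. We also show that these fields admit no complete system of Borel invariants, and that a complete field can have a non linearizable saddle.
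\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and results}

Let $v$ be a holomorphic vector field on $\C^2$. It is \emph{complete} if its solutions exist for all complex times. Its flow is then a holomorphic action
$$\C\times\C^2\to\C^2\ ;\ (t,p)\mapsto\varphi_v^t(p).$$
Denote by $\CC$ the set of complete fields, and by $\Aut$ the group of holomorphic automorphisms of the plane. Two fields $v,v'\in\CC$ are \emph{conjugate} if $\Phi_*v=v'$ for some $\Phi\in\Aut$. They are \emph{orbitally equivalent} if some $\Phi\in\Aut$ sends the orbits of $v$ onto those of $v'$. This paper is about the classification of $\CC$ under these two relations.

\subsection{Historical background}
The subject starts with Suzuki's paper \cite{Su} of 1977. He classified two families of flows on $\C^2$ up to conjugacy: the \emph{algebraic} ones, for which each $\varphi^t$ is polynomial, and the \emph{proper} ones, for which the closure of each orbit is analytic. He also proved that a flow whose generic orbit is a cylinder $\C^*$ has a meromorphic first integral, and is therefore proper. See also Forstneri\v c \cite{Fo}.

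Later classifications assume some algebraicity. Brunella \cite{Bru} determined all complete polynomial vector fields. Bustinduy \cite{Bus} extended this to complete holomorphic fields tangent to a polynomial foliation.

Without such an assumption the problem has, to our knowledge, remained open. Complete fields are the basic tool of Anders\'en--Lempert theory \cite{AL,FK}, yet no method was available to decide whether there are others than the obvious ones; see the last section of \cite{Ku}. For discrete time, Forn\ae ss and Sibony \cite{FS} showed that a generic volume preserving automorphism has dense orbits (see also \cite{ArL}). This has no direct counterpart for flows on the plane, because a volume preserving field on $\C^2$ is Hamiltonian and so has a first integral.

\subsection{Suzuki's normal forms}\label{ss:list}
Up to conjugacy, algebraic and proper flows are generated by the following fields:
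\begin{enumerate}
\item[(S1)] $(a(x)y+b(x))\partial_y$, with $a,b$ entire;
\item[(S2)] $\lambda x\partial_x+\lambda' y\partial_y$;
\item[(S3)] $\lambda x\partial_x+(m\lambda y+x^m)\partial_y$, with $\lambda\ne0$ and $m\in\Z_{\ge0}$;
\item[(S4)] $a(x^my^n)\,(nx\partial_x-my\partial_y)$, with $a$ entire and $m,n\in\Z_{>0}$;
\item[(S5)] the pull-back of a field (S4) by $(x,y)\mapsto(x,x^\ell y+r(x))$, when this pull-back is holomorphic. Here $r$ is a polynomial of degree $<\ell$ with $r(0)\neq0$.
\end{enumerate}
All of them preserve the line $\{x=0\}$. By \emph{Suzuki's problem} we mean the question left open by this classification: is every complete holomorphic vector field on $\C^2$ conjugate to one of these? We show that the answer is no.

\subsection{The basic family}\label{ss:family}
Give $\CC$ the topology of locally uniform convergence. It is then a Polish space (Lemma \ref{L:polish}). We will work with the conjugacy class of a constant field and with its closure:
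$$\T=\{\Phi_*\partial_y\ ;\ \Phi\in\Aut\},\qquad \X=\text{the closure of $\T$ in $\CC$}.$$

Let $P$ be an entire function of one variable without critical points, and set $c=1/P'$. For $\varepsilon,\delta\in\C^*$, consider
\begin{equation}\label{eq:family}
v_{P,\varepsilon,\delta}=\delta\,\partial_x+\Big(1+\varepsilon P'(x)\,y-\frac{\delta}{\varepsilon}\,c'(x)\Big)\partial_y .
\end{equation}
The derivative of $w=c(x)+\varepsilon y$ along this field is $\varepsilon P'(x)w$. Hence
\begin{equation}\label{eq:H}
H(x,y)=\big(c(x)+\varepsilon y\big)\,e^{-\varepsilon P(x)/\delta}
\end{equation}
is a first integral. Since $H$ is affine in $y$ with nowhere vanishing slope, the map $(H,x/\delta)$ is an automorphism of $\C^2$. It sends $v_{P,\varepsilon,\delta}$ to $\partial_y$. Thus $v_{P,\varepsilon,\delta}\in\T$, and each level set of $H$ is a single orbit.

When $\varepsilon$ and $\delta/\varepsilon$ are small, the field \eqref{eq:family} is close to $\partial_y$ on a large ball. The exponential in \eqref{eq:H} nevertheless makes its orbits come back to that ball, at places which we can choose through $P$.

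\subsection{Ergodic flows: main result}
The following lemma makes this precise. Its proof is given in Section \ref{S:return}.

\begin{LEM}[Prescribed returns]\label{LEM:return}
Let $S\subset\C$ be an open square centered at $0$, and let $S_i=S+s_i$, $1\le i\le N$, be translates with pairwise disjoint closures. There is a sequence $v_k\in\T$ converging to $\partial_y$ with the following property. For all $i,j$, all $b\in\C$ and every open set $Q\Subset S_i\times\C$, there are bounded holomorphic functions $t_k:Q\to\C$, defined for large $k$, such that
$$\varphi_{v_k}^{t_k(p)}(p)\longrightarrow p+(s_j-s_i,\,b)\qquad\text{uniformly for }p\in Q.$$
\end{LEM}

Together with Baire's theorem, it leads to our main result.

\begin{THM}\label{THM:main}
Let $(T_k)$ be a sequence of complex numbers tending to infinity. There is a dense $G_\delta$ subset $\G\subset\X$ such that each $v\in\G$ has the following properties.
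\begin{enumerate}
\item The action is free: $\varphi_v^t(p)\ne p$ for all $t\ne0$ and all $p\in\C^2$.
\item A subsequence of $(\varphi_v^{T_k})$ converges locally uniformly to the identity.
\item For $p$ in a dense $G_\delta$ subset of $\C^2$, the sequence $(\varphi_v^{T_k}(p))$ is dense in $\C^2$.
\item The action is ergodic: a Lebesgue measurable union of orbits is null or has null complement. In particular, almost every orbit is dense.
\item No closed analytic curve of $\C^2$ is invariant.
\end{enumerate}
\end{THM}

For $T_k=k$, the time-one map of $v$ is a topologically transitive automorphism without periodic points. Property (5) settles Suzuki's problem.

\begin{COR}
There are complete holomorphic vector fields on $\C^2$, arbitrarily close to $\partial_y$, which are not orbitally equivalent to any of the fields {\rm(S1)--(S5)}.
\end{COR}

Each field in the classifications of \cite{Bru} and \cite{Bus} also has an invariant analytic curve. So no automorphism of $\C^2$ turns the foliation of a field $v\in\G$ into a polynomial one.

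\subsection{Moduli}
One might hope to complete the classification by means of numerical or functional invariants. This cannot be done in a Borel way.

\begin{THM}\label{THM:moduli}
Let $I:\CC\to Z$ be a Borel map to a Polish space which is constant on conjugacy classes. Then $I$ takes the same value on uncountably many fields of $\G$, no two of which are orbitally equivalent.
\end{THM}

\subsection{Singular points}
The fields of $\G$ have no zeros. Suzuki's list is also incomplete for fields with a non degenerate zero.

\begin{THM}\label{THM:saddle}
Let $\alpha>0$ be an irrational number such that
\begin{equation}\label{eq:cremer}
\liminf_{q\to+\infty}\ \operatorname{dist}(q\alpha,\Z)^{1/q}=0 .
\end{equation}
There is a complete holomorphic vector field on $\C^2$ which vanishes at $0$ with linear part $x\partial_x-\alpha y\partial_y$, and whose germ at $0$ is not analytically linearizable. It is not conjugate to any of the fields {\rm(S1)--(S5)}.
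\end{THM}

Condition \eqref{eq:cremer} is Cremer's \cite{Cr}, and it holds on a dense $G_\delta$ set of numbers. Some arithmetic assumption is needed, by Brjuno's linearization theorem \cite{Brj}.

\subsection{Concluding remarks}
Looking for new dynamics in the closure of a conjugacy class is the method of Anosov and Katok \cite{AK}, in the Baire category form due to Fathi and Herman \cite{FH}. It usually starts from a periodic action. Here it starts from a translation, and recurrence is supplied by the family \eqref{eq:family}. The proof of Theorem \ref{THM:moduli} follows a pattern from ergodic theory \cite{dJ,FW}.

Two questions are left open. We do not know whether a holomorphic flow on $\C^2$ can have all its orbits dense; this never happens in $\X$ (Remark \ref{R:minimal}). We also do not know whether \eqref{eq:cremer} is necessary in Theorem \ref{THM:saddle}.

\section{Preliminaries on the space of flows}

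A limit of complete fields need not be complete, so the use of Baire's theorem requires the following standard fact.

\begin{lemma}\label{L:polish}
Let $v_k,v\in\CC$. Then $v_k\to v$ locally uniformly on $\C^2$ if and only if $\varphi_{v_k}\to\varphi_v$ locally uniformly on $\C\times\C^2$. The space $\CC$ is Polish.
\end{lemma}

\begin{proof}
If the flows converge, so do their derivatives at $t=0$.

Conversely, assume $v_k\to v$, and fix a compact set $K$ and $R>0$. Let $B$ be a closed ball containing the $1$-neighborhood of $\{\varphi_v^t(p)\ ;\ |t|\le R,\ p\in K\}$, and let $M$ be a Lipschitz constant of $v$ on $B$. For $p\in K$ and $|t|\le R$, Gronwall's inequality along the segment $[0,t]$ gives
$$|\varphi_{v_k}^t(p)-\varphi_v^t(p)|\le Re^{MR}\sup_B|v_k-v|$$
as long as the trajectory of $v_k$ stays in $B$. For large $k$ the right-hand side is less than $1$. The trajectory then does stay in $B$, and the flows converge.

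Thus $\CC$ is homeomorphic to the set of holomorphic maps $\varphi:\C\times\C^2\to\C^2$ such that $\varphi^0=\mathrm{id}$ and $\varphi^{s+t}=\varphi^s\circ\varphi^t$. This is a closed subset of a separable Fr\'echet space.
\end{proof}

In particular $\X$ is Polish. Each $\Phi\in\Aut$ induces a homeomorphism $\Phi_*$ of $\X$, and $\T$ is a dense orbit of this action. A subset of $\X$ is therefore dense as soon as its closure contains $\Phi_*\partial_y$ for every $\Phi$.

\section{Recurrence and dense orbits}\label{S:recurrence}

In this section we only need the case $P(x)=x$ of \eqref{eq:family}. The field is then $\delta\partial_x+(1+\varepsilon y)\partial_y$, with flow
\begin{equation}\label{eq:flow}
\varphi^t(x,y)=\Big(x+\delta t,\ e^{\varepsilon t}y+\frac{e^{\varepsilon t}-1}{\varepsilon}\Big).
\end{equation}

\begin{lemma}\label{L:translation}
Let $T_k\to\infty$ and $(a,b)\in\C^2$. There is a sequence $v_k\in\T$ such that $v_k\to\partial_y$ and $\varphi_{v_k}^{T_k}$ converges locally uniformly to the translation by $(a,b)$.
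\end{lemma}

\begin{proof}
For large $k$, the numbers
$$\varepsilon_k=\frac{2i\pi}{T_k-b}\qquad\text{and}\qquad\delta_k=\frac{a}{T_k}+\frac1{T_k^2}$$
are nonzero, and they tend to $0$. So $v_k=\delta_k\partial_x+(1+\varepsilon_ky)\partial_y$ belongs to $\T$ and tends to $\partial_y$. Since $\varepsilon_kT_k=2i\pi+\varepsilon_kb$, formula \eqref{eq:flow} gives
$$\varphi_{v_k}^{T_k}(x,y)=\Big(x+a+\frac1{T_k},\ e^{\varepsilon_kb}y+\frac{e^{\varepsilon_kb}-1}{\varepsilon_k}\Big)\longrightarrow(x+a,y+b).$$
\end{proof}

\begin{prop}\label{P:generic}
Properties (1), (2), (3) and (5) of Theorem \ref{THM:main} hold on a dense $G_\delta$ subset of $\X$.
\end{prop}

\begin{proof}
For an integer $m\ge1$ and nonempty open sets $U,V\subset\C^2$, set
\begin{align*}
\mathcal F_m&=\{v\in\X\ ;\ \varphi_v^t(p)\ne p\ \text{ whenever }1/m\le|t|\le m\text{ and }|p|\le m\},\\
\mathcal R_m&=\{v\in\X\ ;\ \textstyle\max_{|p|\le m}|\varphi_v^{T_k}(p)-p|<1/m\ \text{ for some }k\ge m\},\\
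\mathcal O(U,V)&=\{v\in\X\ ;\ \varphi_v^{T_k}(U)\cap V\ne\emptyset\ \text{ for some }k\}.
\end{align*}
These sets are open by Lemma \ref{L:polish}. The set $\mathcal F_m$ contains $\T$, so it is dense.

Fix $\Phi\in\Aut$, and let $v_k$ be given by Lemma \ref{L:translation} for a translation $\tau$. Then $\Phi_*v_k\to\Phi_*\partial_y$, and the time-$T_k$ map of $\Phi_*v_k$ tends to $\Phi\circ\tau\circ\Phi^{-1}$. Taking $\tau=\mathrm{id}$ shows that $\mathcal R_m$ is dense. Taking for $\tau$ a translation which sends a point of $\Phi^{-1}(U)$ into $\Phi^{-1}(V)$ shows that $\mathcal O(U,V)$ is dense.

Now let $v$ belong to all these sets, with $U,V$ in a countable basis of $\C^2$. Properties (1) and (2) are immediate. For each $V$ in the basis, the open set $\bigcup_k\varphi_v^{-T_k}(V)$ meets every $U$, so it is dense. Intersecting over $V$ gives (3).

Finally, suppose that $\Gamma$ is an invariant analytic curve, and let $p$ be a smooth point of $\Gamma$. By (1) we have $v(p)\ne0$, so $\{\varphi_v^t(p)\ ;\ |t|<1\}$ is a neighborhood of $p$ in $\Gamma$. By (2), it contains a point $\varphi_v^{T_k}(p)$ with $|T_k|>1$. This contradicts (1), and (5) follows.
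\end{proof}

\section{Ergodicity}

We now assume Lemma \ref{LEM:return} and finish the proof of Theorem \ref{THM:main}. Let $\mu$ be Lebesgue measure on $\C^2$. For open balls $A,B\subset\C^2$, let $\mathcal E(A,B)$ be the set of $v\in\X$ such that every measurable union $E$ of orbits of $v$ satisfies
\begin{equation}\label{eq:transfer}
\mu(E\cap A)\ge\tfrac12\,\mu(A)\quad\Longrightarrow\quad\mu(E\cap B)\ge\tfrac1{100}\,\mu(B).
\end{equation}

\begin{prop}\label{P:transfer}
The interior of $\mathcal E(A,B)$ is dense in $\X$.
\end{prop}

\begin{proof}
Fix $\Phi\in\Aut$ and pull everything back by $\Phi$. The balls become bounded open sets $A',B'$. The measure becomes $\nu=\rho\mu$, where $\rho=|\det D\Phi|^2$ is positive and continuous. We must find fields arbitrarily close to $\partial_y$ which have a neighborhood in $\X$ where \eqref{eq:transfer} holds for $(A',B',\nu)$.

\smallskip
\emph{Step 1: a grid.} Let $\theta>0$ satisfy $\theta^4=9/10$. For $r>0$, let $S\subset\C$ be the open square centered at $0$ whose sides are parallel to the axes and have length $\theta r$. A \emph{box} is a set $(S+s)\times(S+s')$ with $s,s'\in r(\Z+i\Z)$. Each box fills $9/10$ of its cell in the grid of mesh $r$. For $r$ small enough:
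\begin{itemize}
\item the boxes contained in $A'$ have total $\nu$-measure at least $\frac34\nu(A')$, and likewise for $B'$;
\item on each of these boxes, $\sup\rho\le2\inf\rho$.
\end{itemize}
Fix such an $r$. For each box $Q$, choose concentric open cubes $Q^0\Subset Q^1\Subset Q$ with $\mu(Q^0)=\frac{15}{16}\mu(Q)$.

By Cauchy's estimates, there is $\eta>0$ with the following property. Let $Q,Q'$ be boxes, let $\tau$ be the translation from $Q$ onto $Q'$, and let $g:Q^1\to\C^2$ be holomorphic with $\sup|g-\tau|<\eta$. Then $g$ maps $Q^0$ injectively into $Q'$, with real Jacobian at least $1/2$.

\smallskip
\emph{Step 2: an open set of fields.} Apply Lemma \ref{LEM:return} to the first projections of the boxes contained in $A'$ or in $B'$. These are finitely many translates of $S$ with disjoint closures. We obtain a sequence $v_k\to\partial_y$.

Let $k$ be large. For each pair of boxes $Q\subset A'$ and $Q'\subset B'$, there is a bounded holomorphic function $t_{Q,Q'}$ on $Q^1$ such that the map
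$$g^v_{Q,Q'}(p)=\varphi_v^{\,t_{Q,Q'}(p)}(p),\qquad p\in Q^1,$$
satisfies $\sup|g^v_{Q,Q'}-\tau|<\eta$ when $v=v_k$. Keep $k$ and these finitely many functions fixed. By Lemma \ref{L:polish}, the same inequalities hold for all $v$ in a neighborhood of $v_k$.

\smallskip
\emph{Step 3: transfer of measure.} Take $v$ in this neighborhood. Let $E$ be a measurable union of orbits of $v$ with $\nu(E\cap A')\ge\frac12\nu(A')$. The part of $E$ lying in the boxes of $A'$ has $\nu$-measure at least $\frac14\nu(A')$. So some box $Q\subset A'$ satisfies $\nu(E\cap Q)\ge\frac14\nu(Q)$. It follows that
$$\mu(E\cap Q)\ge\tfrac18\,\mu(Q)\qquad\text{and}\qquad\mu(E\cap Q^0)\ge\tfrac1{16}\,\mu(Q).$$
Let $Q'\subset B'$ be any box. The map $g^v_{Q,Q'}$ moves each point along its own orbit, so it sends $E\cap Q^0$ into $E\cap Q'$. Hence
$$\mu(E\cap Q')\ge\tfrac1{32}\,\mu(Q')\qquad\text{and}\qquad\nu(E\cap Q')\ge\tfrac1{64}\,\nu(Q').$$
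Summing over $Q'$ gives $\nu(E\cap B')\ge\frac3{256}\nu(B')>\frac1{100}\nu(B')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}]
Let $\G$ be the intersection of the set given by Proposition \ref{P:generic} with the interiors of the sets $\mathcal E(A,B)$, where $A$ and $B$ have rational centers and radii. It is a dense $G_\delta$ subset of $\X$. Only (4) remains to be checked.

Let $v\in\G$, and suppose that a measurable union of orbits $E$ and its complement both have positive measure. By Lebesgue's density theorem, there are balls $A,B$ with
$$\mu(E\cap A)>\tfrac12\,\mu(A)\qquad\text{and}\qquad\mu(E\cap B)<\tfrac1{100}\,\mu(B).$$
These strict inequalities persist for nearby rational balls, which contradicts \eqref{eq:transfer}. So the action is ergodic.

The saturation of a nonempty open set therefore has full measure. Applying this to a countable basis shows that almost every orbit is dense.
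\end{proof}

\begin{remark}\label{R:minimal}\rm
No $v\in\X$ has all its orbits dense. Otherwise, by compactness, there would be times $t_1,\dots,t_n$ with
$$\max_{|p|\le2}\ \min_i|\varphi_v^{t_i}(p)|<1.$$
This condition is open, so it would hold for some field of $\T$. Such a field has a non constant entire first integral $H$. We would get $\max_{|p|\le2}|H|\le\max_{|p|\le1}|H|$, contrary to the maximum principle.
\end{remark}

\section{Moduli}

\begin{lemma}\label{L:orbital}
If $v_0,v\in\G$ are orbitally equivalent through $\Phi$, then $\Phi_*v_0=\lambda v$ for a constant $\lambda\in\C^*$.
\end{lemma}

\begin{proof}
The fields $\Phi_*v_0$ and $v$ have no zeros and define the same foliation. So $\Phi_*v_0=fv$ with $f$ entire and nowhere zero. Since the action of $v$ is free, $t\mapsto\varphi_v^t(p)$ identifies $\C$ with the leaf through $p$. On this leaf, $fv$ becomes the complete field $f(\varphi_v^t(p))\,\partial_t$. A complete field on $\C$ is affine, and is constant if it has no zero. Thus $f$ is constant on each orbit. Some orbit is dense, so $f$ is constant.
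\end{proof}

\begin{prop}\label{P:meagre}
Each orbital equivalence class meets $\G$ in a meagre subset of $\X$.
\end{prop}

\begin{proof}
Let $v_0\in\G$. By Theorem \ref{THM:main}(2), there is a sequence $R_k\to\infty$ with $\varphi_{v_0}^{R_k}\to\mathrm{id}$. If $v\in\G$ is orbitally equivalent to $v_0$, Lemma \ref{L:orbital} gives $\lambda\in\C^*$ such that
\begin{equation}\label{eq:rigid}
\varphi_v^{\lambda R_k}(0)\longrightarrow0 .
\end{equation}
Let $\mathcal D_m$ be the set of $v\in\X$ for which there is $k\ge m$ with
$$|\varphi_v^{\lambda R_k}(0)|>1\qquad\text{for all $\lambda$ such that }1/m\le|\lambda|\le m.$$
This set is open. It contains $\T$, because $t\mapsto\varphi_v^t(0)$ is a proper map when $v\in\T$. So $\bigcap_m\mathcal D_m$ is a dense $G_\delta$. None of its elements satisfies \eqref{eq:rigid}, for any $\lambda\in\C^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:moduli}]
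We use the topological zero-one law \cite[Theorem 8.46]{Ke}: if a group acts by homeomorphisms on a Polish space with a dense orbit, then every invariant Borel set is meagre or comeagre. It applies to the action of $\Aut$ on $\X$.

Let $(W_n)$ be a countable basis of $Z$. For each $n$, either $I^{-1}(W_n)\cap\X$ or its complement is comeagre in $\X$. Intersect all these comeagre sets with $\G$. We obtain a comeagre set on which $I$ is constant. By Proposition \ref{P:meagre}, it meets uncountably many orbital equivalence classes.
\end{proof}

\section{Construction of the return maps}\label{S:return}

This section proves Lemma \ref{LEM:return}. We first build a function $P$ which takes nearly the same values on all the squares $S_i$. We then read the return maps off the first integral \eqref{eq:H}.

\subsection{A function without critical points}
The next lemma is a simple case of the method of Gunning and Narasimhan \cite{GN}.

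\begin{lemma}\label{L:noncritical}
There are entire functions $P_k$ without critical points such that, for each $i$, we have $P_k(x)\to x-s_i$ and $P_k'(x)\to1$ uniformly on $\overline{S_i}$.
\end{lemma}

\begin{proof}
Define $f(x)=x-s_i$ on $\overline{S_i}$. For $1\le i<N$, join a point $z_i\in\partial S_i$ to a point $z_i'\in\partial S_{i+1}$ by a simple polygonal arc $\gamma_i$. Choose these arcs pairwise disjoint, and meeting the closed squares only at their endpoints. The union $K$ of the closed squares and the arcs is a chain, so $\C\setminus K$ is connected.

Fix $\eta>0$. There is a continuous function $g:K\to\C$ which vanishes on the squares and satisfies
\begin{equation}\label{eq:periods}
\Big|\int_{\gamma_i}e^{g(x)}dx-\big(f(z_i')-f(z_i)\big)\Big|<\eta\qquad(1\le i<N).
\end{equation}
Indeed, since $z_i'\ne z_i$, we can choose $\kappa_i\in\C$ such that $e^{\kappa_i}(z_i'-z_i)$ is within $\eta/2$ of $f(z_i')-f(z_i)$. Set $g=\kappa_i$ on $\gamma_i$, except on two end pieces where $g$ passes linearly from $\kappa_i$ to $0$. Then \eqref{eq:periods} holds if these pieces are short enough.

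The function $g$ is continuous on $K$ and holomorphic in its interior. By Mergelyan's theorem, it is a uniform limit on $K$ of polynomials $g_n$. The entire functions
$$F_n(x)=\int_{s_1}^xe^{g_n(\xi)}d\xi$$
have no critical points, and $F_n'\to1$ uniformly on the closed squares. Integrating along paths in $K$ and using \eqref{eq:periods}, we see that $F_n-f$ converges uniformly on each $\overline{S_i}$ to a constant of modulus less than $N\eta$. Take $\eta=1/k$, and $P_k=F_n$ with $n$ large enough.
\end{proof}

\subsection{Proof of Lemma \ref{LEM:return}}
Let $c_k=1/P_k'$. Consider the fields \eqref{eq:family} with $P=P_k$ and $\delta=\varepsilon^2$:
$$v_k=\varepsilon_k^2\,\partial_x+\big(1+\varepsilon_kP_k'(x)\,y-\varepsilon_kc_k'(x)\big)\partial_y\ \in\T .$$
Choose $\varepsilon_k\in(0,1/k)$ so small that $|v_k-\partial_y|<1/k$ on the ball of radius $k$. Then $v_k\to\partial_y$.

On compact subsets of $S_i\times\C$, the function $c_k(x)+\varepsilon_ky$ tends uniformly to $1$. On such a subset and for large $k$, we may therefore define
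$$G_k(x,y)=P_k(x)-\varepsilon_k\log\big(c_k(x)+\varepsilon_ky\big)$$
with the principal branch of the logarithm. We have
\begin{equation}\label{eq:G}
G_k(x,y)\longrightarrow x-s_i\qquad\text{locally uniformly on }S_i\times\C .
\end{equation}
The first integral \eqref{eq:H} of $v_k$ equals $e^{-G_k/\varepsilon_k}$ wherever $G_k$ is defined, over any of the squares. Its level sets are orbits. Hence two points at which $G_k$ takes the same value lie on the same orbit of $v_k$.

Fix $i,j,b$ and $Q\Subset S_i\times\C$. For $p=(x,y)\in Q$, write $x_0=x+s_j-s_i$. Choose $r>0$ such that the closed discs $|\xi-x_0|\le r$ stay in a fixed compact subset of $S_j$ as $p$ runs over $Q$. By \eqref{eq:G}, there are numbers $e_k\to0$ such that
$$\big|G_k(\xi,y+b)-G_k(x,y)-(\xi-x_0)\big|\le e_k\qquad\text{for }p\in Q\text{ and }|\xi-x_0|\le r .$$
As soon as $e_k<r$, Rouch\'e's theorem shows that the equation
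$$G_k(\xi,y+b)=G_k(x,y)$$
has exactly one solution $\xi_k(p)$ in this disc, and that it is a simple root. It satisfies $|\xi_k(p)-x_0|\le e_k$, and it is holomorphic in $p$ by the implicit function theorem.

The points $p$ and $(\xi_k(p),y+b)$ lie on the same orbit of $v_k$, along which the first coordinate has constant speed $\varepsilon_k^2$. The function $t_k(p)=(\xi_k(p)-x)/\varepsilon_k^2$ is bounded and holomorphic on $Q$, and
$$\varphi_{v_k}^{t_k(p)}(p)=(\xi_k(p),\,y+b)\longrightarrow(x+s_j-s_i,\,y+b)$$
uniformly on $Q$. This proves Lemma \ref{LEM:return}, and completes the proofs of Theorems \ref{THM:main} and \ref{THM:moduli}. \qed

\section{The case of a singular point}

We finally prove Theorem \ref{THM:saddle}. Set $L=x\partial_x-\alpha y\partial_y$, and let $\mathcal S$ be the closure in $\CC$ of
$$\{\Phi_*L\ ;\ \Phi\in\Aut,\ \Phi(0)=0,\ D\Phi(0)=\mathrm{id}\}.$$
This is a Polish space, and each $v\in\mathcal S$ vanishes at $0$ with linear part $L$.

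Since $\alpha$ is irrational, $L$ has no resonance. So there is a unique formal diffeomorphism $\hat\Phi_v$ tangent to the identity such that $(\hat\Phi_v)_*L=v$. Each of its coefficients is a polynomial in finitely many Taylor coefficients of $v$, hence is continuous in $v$. The germ of $v$ is analytically linearizable if and only if $\hat\Phi_v$ converges.

\subsection{Almost commuting automorphisms}
By \eqref{eq:cremer}, there are positive integers $p_j,q_j\to\infty$ with $|p_j-\alpha q_j|^{1/q_j}\to0$. Set $d_j=|p_j-\alpha q_j|$ and $n_j=p_j+q_j$. Since $n_j/q_j\to1+\alpha$, we have
\begin{equation}\label{eq:small}
d_j^{1/n_j}\longrightarrow0 .
\end{equation}
Let $u_j=d_j^{-1/2}x^{p_j}y^{q_j}$ and
$$h_j(x,y)=\big(xe^{q_ju_j},\ ye^{-p_ju_j}\big).$$
This map preserves $u_j$, so it is an automorphism: its inverse is obtained by changing the signs in the exponentials. Since $L(u_j)=(p_j-\alpha q_j)u_j$, we get
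$$(h_j)_*L=L+(p_j-\alpha q_j)\,u_j\,(q_jx\partial_x-p_jy\partial_y).$$
On the bidisc of radius $R$, the components of the last term are bounded by $n_jd_j^{1/2}R^{n_j+1}$. This tends to $0$ by \eqref{eq:small}. Therefore $(h_j)_*L\to L$.

\subsection{Proof of Theorem \ref{THM:saddle}}
For $m\ge1$, let $\mathcal N_m$ be the set of $v\in\mathcal S$ such that, for some $n\ge m$, a coefficient of degree $n$ of $\hat\Phi_v$ has modulus greater than $m^n$. This set is open. Let us show that it is dense.

Let $\Phi\in\Aut$ fix $0$ and be tangent to the identity there. The fields $v_j=(\Phi\circ h_j)_*L$ belong to $\mathcal S$ and converge to $\Phi_*L$. Moreover,
$$\hat\Phi_{v_j}=\Phi\circ h_j=\Phi+(q_jxu_j,\,-p_jyu_j)+(\text{terms of degree}\ge n_j+2).$$
The coefficient of $x^{p_j+1}y^{q_j}$ in the first component is thus $a_j+q_jd_j^{-1/2}$, where $a_j$ is the corresponding coefficient of $\Phi$. Since $\Phi$ is entire, $a_j\to0$. By \eqref{eq:small}, we get $|a_j+q_jd_j^{-1/2}|>m^{n_j+1}$ for large $j$. Hence $v_j\in\mathcal N_m$ for large $j$, and $\mathcal N_m$ is dense.

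By Baire's theorem, there is a field $v\in\bigcap_m\mathcal N_m$. It is complete, and $\hat\Phi_v$ diverges.

It remains to compare $v$ with the list of Section \ref{ss:list}. The fields (S1), (S4) and (S5) have a non constant holomorphic first integral. The field $v$ has none, since $L$ has no non constant formal one. A field (S3) has no zero with irrational ratio of eigenvalues. The fields (S2) are linear, and $v$ is not linearizable at $0$. So $v$ is conjugate to none of them. \qed

\begin{thebibliography}{99}

\bibitem{AL} E. Anders\'en and L. Lempert, \emph{On the group of holomorphic automorphisms of $\C^n$}, Invent. Math. 110 (1992).

\bibitem{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).

\bibitem{ArL} L. Arosio and F. L\'arusson, \emph{Chaotic holomorphic automorphisms of Stein manifolds with the volume density property}, J. Geom. Anal. 29 (2019).

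\bibitem{Brj} A. D. Brjuno, \emph{Analytic form of differential equations I, II}, Trans. Moscow Math. Soc. 25 (1971) and 26 (1972).

\bibitem{Bru} M. Brunella, \emph{Complete polynomial vector fields on the complex plane}, Topology 43 (2004).

\bibitem{Bus} A. Bustinduy, \emph{Complete holomorphic vector fields on $\C^2$ whose underlying foliation is polynomial}, Internat. J. Math. 21 (2010).

\bibitem{Cr} H. Cremer, \emph{\"Uber die H\"aufigkeit der Nichtzentren}, Math. Ann. 115 (1938).

\bibitem{dJ} A. del Junco, \emph{Disjointness of measure-preserving transformations, minimal self-joinings and category}, in Ergodic Theory and Dynamical Systems I, Progr. Math. 10, Birkh\"auser, 1981.

\bibitem{FH} A. Fathi and M. R. Herman, \emph{Existence de diff\'eomorphismes minimaux}, Ast\'erisque 49 (1977).

\bibitem{FW} M. Foreman and B. Weiss, \emph{An anti-classification theorem for ergodic measure preserving transformations}, J. Eur. Math. Soc. 6 (2004).

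\bibitem{FS} J. E. Forn\ae ss and N. Sibony, \emph{The closing lemma for holomorphic maps}, Ergodic Theory Dynam. Systems 17 (1997).

\bibitem{Fo} F. Forstneri\v c, \emph{Actions of $(\mathbb R,+)$ and $(\C,+)$ on complex manifolds}, Math. Z. 223 (1996).

\bibitem{FK} F. Forstneri\v c and F. Kutzschebauch, \emph{The first thirty years of Anders\'en--Lempert theory}, arXiv:2111.08802.

\bibitem{GN} R. C. Gunning and R. Narasimhan, \emph{Immersion of open Riemann surfaces}, Math. Ann. 174 (1967).

\bibitem{Ke} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Grad. Texts in Math. 156, Springer, 1995.

\bibitem{Ku} F. Kutzschebauch, \emph{Flexibility properties in complex analysis and affine algebraic geometry}, arXiv:1309.3070.

\bibitem{Su} M. Suzuki, \emph{Sur les op\'erations holomorphes du groupe additif complexe sur l'espace de deux variables complexes}, Ann. Sci. \'Ecole Norm. Sup. (4) 10 (1977), 517--546.

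\end{thebibliography}

\end{document}
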